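# Two classes of tight II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that all separable non-prime II₁ factors, and the group factors of all higher rank lattices, are tight in the sense of Popa. In particular, each of $L(F_2)\,\bar\otimes\,L(F_2)$ and $L(SL_3(\mathbf Z))$ is the closed linear span of a product of two hyperfinite subfactors.

## Introduction.

Ge and Popa [3] studied II₁ factors $M$ that can be assembled from two hyperfinite subfactors $R_0$ and $R_1$. The factor is *thin* if these can be chosen so that $R_0R_1$ spans a dense subspace of $L^2(M)$. It is *weakly thin* if the same holds for $R_0XR_1$, with $X\subset L^2(M)$ a finite set. Using Voiculescu's free entropy [15], they proved that the free group factors are not weakly thin.

Popa [11], [12] later introduced a stronger property. He calls $M$ *tight* if $R_0$ and $R_1$ can be chosen so that
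$$R_0\vee R_1^{op}=B(L^2(M)),$$
where $R_0$ acts on the left and $R_1$ on the right. Every nonzero vector is then cyclic, so tight factors are thin. Popa conjectured that $M$ is tight whenever all of its amplifications are singly generated. By the recent solution of the generator problem [9], every separable II₁ factor satisfies this hypothesis. The conjecture therefore fails for the free group factors, and the problem is to decide which factors are tight.

The known examples of weakly thin factors come from property $\Gamma$, from Cartan subalgebras, from symmetric enveloping algebras of hyperfinite subfactors, or from groups that are products of two amenable subgroups; see [3] and [12]. Non-prime factors [3] and $L(SL_3(\mathbf Z))$ [13] have long been known to be singly generated, and they are natural test cases for the conjecture. To our knowledge, even weak thinness was open for $L(F_2)\,\bar\otimes\,L(F_2)$ and for $L(SL_3(\mathbf Z))$.

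We prove the conjecture in both cases. Every tensor product of two separable II₁ factors is tight (Theorem 3.2). So is $L(\Gamma)$, for every lattice $\Gamma$ in a connected semisimple Lie group with trivial centre, no compact factors and real rank at least two (Theorem 4.3).

Both results follow from a dimension count (Theorem 2.4). Suppose that for every finite set $F\subset M$ there are two roughly orthonormal families of $m$ unitaries, $(a_i)$ and $(b_j)$, such that the products $a_iFb_j$ lie near a subspace of dimension much smaller than $m^2$. Then $M$ is tight. The families need not lie in amenable subalgebras. For groups this is a condition on product sets. A condition of the same kind was used by Slutsky [14] to prove fixed price one, also with applications to direct products and higher rank lattices.

The construction of $R_0$ and $R_1$ by successive refinement of matrix subalgebras follows Popa [11], [12]. We also use the double ergodicity theorem of Das and Peterson [1], and a second moment estimate of the type known as decoupling in quantum information theory [4].

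## §1. Notation and preliminary lemmas.

*Factors.* Throughout, $M$ is a II₁ factor with separable predual and trace $\tau$. We regard $M$ as a subspace of $L^2(M)$, with $\langle x,y\rangle=\tau(y^*x)$ and norm $\|\cdot\|_2$. The operator norm is $\|\cdot\|$.

*Trace class operators.* For a vector $\xi$ in a Hilbert space, $[\xi]$ is the operator $\eta\mapsto\langle\eta,\xi\rangle\xi$. The trace norm and the Hilbert–Schmidt norm are $\|\cdot\|_{\rm Tr}$ and $\|\cdot\|_{\rm HS}$. A *density operator* is a positive operator of trace one. For finite families of vectors $\xi=(\xi_i)$ and $\eta=(\eta_i)$, normed by $\|\xi\|^2=\sum\|\xi_i\|^2$, the Cauchy–Schwarz inequality gives
$$\Big\|\sum_i[\xi_i]-\sum_i[\eta_i]\Big\|_{\rm Tr}\le(\|\xi\|+\|\eta\|)\,\|\xi-\eta\|.\tag{1}$$
The sum $\sum[\xi_i]$ is unchanged if the family is transformed by a scalar unitary matrix.

*Bessel families.* Unitaries $a_1,\dots,a_m\in M$ form a *Bessel family* if their Gram matrix has norm at most $2$. Equivalently,
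$$\sum_{i=1}^m|\tau(a_i^*\xi)|^2\le2\|\xi\|_2^2\qquad(\xi\in L^2(M)).\tag{2}$$

*Ultrapowers.* $M^\omega$ is the tracial ultrapower along a free ultrafilter on $\mathbf N$. It is a II₁ factor. Unitaries and finite unital systems of matrix units in $M^\omega$ lift to sequences of the same kind in $M$. We use Popa's theorem [10] that $M^\omega$ contains a Haar unitary which is free from $M$.

The first lemma is a form of the theorem of Das and Peterson [1], which extends a theorem of Kaimanovich [8] for groups. We include a direct proof.

**Lemma 1.1.** *Let $Z\subset L^2(M)$ be a finite set of unit vectors and let $\delta>0$. There are finitely supported probability measures $\alpha$ and $\beta$ on the unitary group of $M$ such that the density operators*
$$\Theta(z)=\iint[uzv]\,d\alpha(u)\,d\beta(v)$$
*satisfy $\|\Theta(z)-\Theta(z')\|_{\rm Tr}\le\delta$ for all $z,z'\in Z$.*

*Proof.* Let $\mu$ be a probability measure carried by a countable $\|\cdot\|_2$-dense set of unitaries, each of which has positive mass. We first show that an operator $T\in B(L^2(M))$ is scalar if
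$$\langle T\xi,\eta\rangle=\int\langle T(u\xi),u\eta\rangle\,d\mu(u)=\int\langle T(\xi u),\eta u\rangle\,d\mu(u)\qquad(\xi,\eta\in L^2(M)).\tag{3}$$
We may assume $T=T^*$.

Fix a unitary $x$ with $\mu(x)>0$ and an element $y\in M$ orthogonal to $x$. Put $a=yx^*$, so that $\tau(a)=0$. Let $u_1,\dots,u_N$ be independent with law $\mu$, let $g_d=u_1\cdots u_d$ and $g_0=1$, and put
$$Y_d=\mu(x)^{-1}\,1_{\{u_d=x\}}\;g_{d-1}\,a\,g_{d-1}^*\qquad(1\le d\le N).$$
When $u_d=x$, the element $g_{d-1}ag_{d-1}^*g_N$ is the word $g_N$ with its $d$-th letter replaced by $y$. Repeated use of (3) therefore gives $\langle Ty,x\rangle=\mathbf E\langle T(Y_dg_N),g_N\rangle$ for every $d$. Averaging over $d$,
$$|\langle Ty,x\rangle|^2\le\|T\|^2\,N^{-2}\;\mathbf E\Big\|\sum_{d=1}^NY_d\Big\|_2^2.\tag{4}$$

Let $\Psi(\xi)=\int u\xi u^*\,d\mu(u)$. By strict convexity, a vector fixed by this contraction commutes with all unitaries, and so is scalar. By the mean ergodic theorem, $\|\sum_{j<n}\Psi^j(a)\|_2=o(n)$. Now
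$$\mathbf E\|Y_d\|_2^2=\mu(x)^{-1}\|a\|_2^2,\qquad \mathbf E\langle Y_{d'},Y_d\rangle=\langle\Psi^{d'-d-1}(a),x^*ax\rangle\quad(d<d').$$
So the right side of (4) tends to $0$ as $N\to\infty$. Hence $Tx\in\mathbf Cx$, and by continuity every unitary is an eigenvector of $T$. Unitaries that are not orthogonal have the same eigenvalue. The unitary group is connected and spans $M$, so $T$ is scalar.

Define commuting contractions $P$ and $Q$ of the trace class by
$$P[\xi]=\int[u\xi]\,d\mu(u),\qquad Q[\xi]=\int[\xi u]\,d\mu(u).$$
An operator annihilates the ranges of $1-P$ and $1-Q$ exactly when it satisfies (3). By the Hahn–Banach theorem, the sum of these ranges is dense in the operators of trace zero. The contractions $n^{-2}\sum_{i,j<n}P^iQ^j$ tend to zero pointwise on both ranges, and hence on each $[z]-[z']$. It now suffices to take $n$ large, and to let $\alpha=\beta$ be a finitely supported probability measure close in total variation to $n^{-1}\sum_{i<n}\mu^{*i}$. ∎

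The next lemma is contained in the solution by He, Tang and Zhang [5] of Kadison's problem on orthonormal bases of unitaries. We give a short proof which, like theirs, rests on a Lyapunov-type argument.

**Lemma 1.2.** *Let $F\subset M$ be finite and let $\varepsilon>0$. For every large enough $n$ there are $n$ orthonormal unitaries in $M$ whose span is within $\|\cdot\|_2$-distance $\varepsilon$ of every element of $F$.*

*Proof.* We claim that for any contraction $y\in M$ and any $x_1,\dots,x_k\in M$ there is a unitary $u$ with $\langle u,x_i\rangle=\langle y,x_i\rangle$ for all $i$. The contractions satisfying these equations form a nonempty weak\* compact convex set. Let $u$ be an extreme point, and write $u=v|u|$ with $v$ unitary. If $|u|\ne1$, then $|u|$ has a nonzero spectral projection $f$ with $|u|f\le(1-\eta)f$ for some $\eta>0$. Since $fMf$ is infinite dimensional, it contains an element $h\ne0$ with $\|h\|\le\eta$ and $\langle vh,x_i\rangle=0$ for all $i$. Both $u+vh$ and $u-vh$ then lie in the set, a contradiction. This proves the claim. Taking $y=0$, we see that a finite orthonormal set of unitaries can always be enlarged.

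It remains to enlarge such a set so that its span approximates one given $x\in M$. Let $r_0\in M$ be the component of $x$ orthogonal to the set. Given $r_j\ne0$, apply the claim to $y=r_j/\|r_j\|$. It gives a unitary $u_j$, orthogonal to all those chosen before, with
$$\langle r_j,u_j\rangle=s_j:=\|r_j\|_2^2/\|r_j\|.$$
Put $r_{j+1}=r_j-s_ju_j$. Then
$$\|r_{j+1}\|_2^2=\|r_j\|_2^2-s_j^2,\qquad\|r_{j+1}\|^2\le\|r_j\|^2+3\|r_j\|_2^2.$$
Thus $\sum s_j^2<\infty$ and $\|r_j\|^2=O(j)$. If $\|r_j\|_2>\varepsilon$ for all $j$, then $\sum s_j^2\ge\varepsilon^4\sum\|r_j\|^{-2}=\infty$, which is impossible. ∎

**Lemma 1.3.** *Let $e\in M^\omega$ be a projection of trace $t>0$ which is free from $M$. Let $x_1,\dots,x_r\in M$ be orthogonal in $L^2(M)$, with*
$$0.99\le\|x_j\|_2^2\le1.01,\qquad t\,\Big\|\sum_jx_j^*x_j\Big\|\le10^{-4}.$$
*Let $X$ be the column with entries $ex_1,\dots,ex_r$. Then the spectrum of $(XX^*)^{1/2}$ in $M_r(eM^\omega e)$ lies in $[0.98,\,1.02]$.*

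*Proof.* Let $H$ be the $L^2$-space of the algebra generated by $M$ and $e$. Let $P$ be the projection onto the closed span of $1$ and the reduced words that begin with $e-t$. By freeness,
$$PxP=\tau(x)P\quad(x\in M),\qquad(1-P)e(1-P)=t(1-P).$$
In particular $\|(1-P)e\|^2\le t<10^{-3}$.

For a unit vector $\xi=(\xi_j)\in(eH)^r$ we have
$$X^*\xi=\sum_jx_j^*P\xi_j+\sum_jx_j^*(1-P)\xi_j.$$
The first sum has squared norm $\sum_j\|x_j\|_2^2\|P\xi_j\|^2$, which lies in $[0.99(1-t),\,1.01]$. The second has norm at most $\|\sum x_j^*x_j\|^{1/2}t^{1/2}\le0.01$. Hence $0.98\le\|X^*\xi\|\le1.02$. ∎

## §2. Small products and tightness.

**Definition 2.1.** We say that $M$ has *small products* if for every finite $F\subset M$ and every $\varepsilon>0$ there are $m\ge1$, Bessel families of unitaries $a_1,\dots,a_m$ and $b_1,\dots,b_m$, and a subspace $K\subset L^2(M)$, such that

(a) the $\|\cdot\|_2$-distance from $a_izb_j$ to $K$ is at most $\varepsilon$, for all $i,j$ and all $z\in F$;

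(b) $\dim K\le\varepsilon m^2$.

Small products allow the averages in Lemma 1.1 to be replaced by uniform averages over nearly orthonormal families.

**Lemma 2.2.** *Suppose $M$ has small products. Let $p,q\in M$ be nonzero projections, let $Z\subset pMq$ be a nonempty finite set with $\|z\|_2=1$ for $z\in Z$, and let $0<\delta<1$. Then there are integers $1\le r,s\le k$, orthogonal families $x_1,\dots,x_r\in Mp$ and $y_1,\dots,y_s\in qM$, and a density operator $\sigma$ on $L^2(M)$, such that*

(i) *all the numbers $\|x_j\|_2^2$ and $\|y_l\|_2^2$ lie in $[1-\delta,1+\delta]$;*

(ii) *$\|\sum_jx_j^*x_j\|\le k/\tau(p)$ and $\|\sum_ly_ly_l^*\|\le k/\tau(q)$;*

(iii) *for every $z\in Z$,*
$$\Big\|\frac{\tau(p)\tau(q)}{k^2}\sum_{j,l}[x_jzy_l]-\sigma\Big\|_{\rm Tr}\le\delta.$$

*Proof.* Let $C=\max_{z\in Z}\|z\|\ge1$ and $\eta=\delta^3/(16C^2)$. Choose $0<\gamma<1$, and then $0<\varepsilon\le\delta/16$, so that
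$$\frac{2\gamma}{\tau(p)}+\frac{2\gamma}{\tau(q)}+\frac{3C|Z|\sqrt\varepsilon}{\gamma}\le\eta.\tag{5}$$
Take $\alpha$, $\beta$ and $\Theta$ from Lemma 1.1, with $\delta/4$ in place of $\delta$. Apply Definition 2.1 to $\varepsilon$ and
$$F=\{uzv: u\in\operatorname{supp}\alpha,\ z\in Z,\ v\in\operatorname{supp}\beta\}.$$
This gives $m$, $(a_i)$, $(b_i)$ and $K$. Let $k=\lceil\gamma m\rceil$, so that $k\le m$.

For $1\le j,l\le k$, choose $I_j$ and $J_l$ uniformly in $\{1,\dots,m\}$, choose $u_j$ with law $\alpha$, and choose $v_l$ with law $\beta$, all independently. Put
$$c_j=a_{I_j}u_j,\qquad d_l=v_lb_{J_l},\qquad\rho(z)=k^{-2}\sum_{j,l=1}^k[c_jzd_l].$$
Then $\mathbf E\rho(z)=\Phi(\Theta(z))$, where $\Phi[\xi]=m^{-2}\sum_{i,i'}[a_i\xi b_{i'}]$ is an average of unitary conjugations. Fix $z_0\in Z$ and let $\sigma=\mathbf E\rho(z_0)$. Then
$$\|\mathbf E\rho(z)-\sigma\|_{\rm Tr}\le\delta/4\qquad(z\in Z).\tag{6}$$

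We next estimate the fluctuation of $\rho(z)$. Let $P_K$ be the projection onto $K$, and put
$$A_{jl}=[P_K(c_jzd_l)],\qquad A(z)=k^{-2}\sum_{j,l}A_{jl}.$$
By (1) and Definition 2.1(a),
$$\|A(z)-\rho(z)\|_{\rm Tr}\le2\varepsilon.\tag{7}$$

The operators $A_{jl}$ and $A_{j'l'}$ are independent if $j\ne j'$ and $l\ne l'$. In all cases their covariance in the Hilbert–Schmidt inner product is at most
$$\mathbf E\operatorname{Tr}(A_{jl}A_{j'l'})=\mathbf E|\langle\zeta,c_{j'}zd_{l'}\rangle|^2,\qquad\text{where }\zeta=P_K(c_jzd_l).$$
This is always at most $1$. If $l\ne l'$, then $J_{l'}$ is independent of $\zeta$, $c_{j'}$ and $v_{l'}$, and
$$\langle\zeta,c_{j'}zd_{l'}\rangle=\tau\big(b_{J_{l'}}^*\,v_{l'}^*z^*c_{j'}^*\zeta\big).$$
So by (2) the expectation is at most $2C^2/m$. The same bound holds if $j\ne j'$, by averaging over $I_{j'}$. Therefore
$$\mathbf E\|A(z)-\mathbf EA(z)\|_{\rm HS}^2\le k^{-4}\Big(k^2+2k^3\cdot\frac{2C^2}m\Big)\le\frac{5C^2}{k^2}.$$
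These operators are supported on $K$, and $\dim K\le\varepsilon m^2\le\varepsilon k^2/\gamma^2$. It follows that
$$\mathbf E\|A(z)-\mathbf EA(z)\|_{\rm Tr}\le3C\sqrt\varepsilon/\gamma.\tag{8}$$

Let $G$ and $G'$ be the Gram matrices of the families of unit vectors $\tau(p)^{-1/2}c_jp$ and $\tau(q)^{-1/2}qd_l$. For $j\ne j'$ we have $\langle c_jp,c_{j'}p\rangle=\tau(a_{I_{j'}}^*c_jpu_{j'}^*)$. So (2) gives $\mathbf E|G_{jj'}|^2\le2/(m\tau(p))$, and $G'$ is treated in the same way. As $k-1<\gamma m$, we get
$$k^{-1}\,\mathbf E\|G-1\|_{\rm HS}^2\le\frac{2\gamma}{\tau(p)},\qquad k^{-1}\,\mathbf E\|G'-1\|_{\rm HS}^2\le\frac{2\gamma}{\tau(q)}.\tag{9}$$

By (5), (8) and (9), we can fix an outcome for which
$$k^{-1}\|G-1\|_{\rm HS}^2+k^{-1}\|G'-1\|_{\rm HS}^2+\sum_{z\in Z}\|A(z)-\mathbf EA(z)\|_{\rm Tr}\le\eta.$$
For this outcome, (6) and (7) give
$$\|\rho(z)-\sigma\|_{\rm Tr}\le4\varepsilon+\eta+\delta/4\le3\delta/4\qquad(z\in Z).\tag{10}$$

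Transform the two families of unit vectors by scalar unitary matrices that diagonalize $G$ and $G'$. We obtain orthogonal families $x_1,\dots,x_k\in Mp$ and $y_1,\dots,y_k\in qM$ with
$$\sum_jx_j^*x_j=\frac{k}{\tau(p)}\,p,\qquad\sum_ly_ly_l^*=\frac k{\tau(q)}\,q,\qquad\frac{\tau(p)\tau(q)}{k^2}\sum_{j,l}[x_jzy_l]=\rho(z).$$
Discard those $x_j$ and $y_l$ that violate (i). Then (i) and (ii) hold.

The numbers $\lambda_j=\|x_j\|_2^2$ are the eigenvalues of $G$. A discarded $x_j$ satisfies $\lambda_j\le2\delta^{-2}(\lambda_j-1)^2$, so the discarded $\lambda_j$ have sum at most $2\delta^{-2}\eta k$. Moreover,
$$\sum_{l=1}^k\|x_jzy_l\|_2^2\le\frac{kC^2\lambda_j}{\tau(q)}.$$
Hence discarding the $x_j$ removes from $\rho(z)$ a positive operator of trace at most $2C^2\eta/\delta^2=\delta/8$. The same is true of the $y_l$. Together with (10), this proves (iii). Since $\delta<1$, neither of the remaining families is empty. ∎

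We now turn these families into matrix units. They account for only a small corner of the resulting matrix algebras, but the size of that corner is a universal constant.

**Lemma 2.3.** *Let $M$, $p$, $q$ and $Z$ be as in Lemma 2.2. There are $n\ge2$ and systems of matrix units $(f_{ij})_{i,j\le n}$ and $(g_{ij})_{i,j\le n}$ in $M$, with $\sum f_{ii}=p$ and $\sum g_{ii}=q$, such that the density operators*
$$D(z)=\sum_{j,l=1}^n[f_{1j}\,z\,g_{l1}]$$
*satisfy*
$$\|D(z)-D(z')\|_{\rm Tr}<2-10^{-8}\qquad(z,z'\in Z).\tag{11}$$

*Proof.* The left side of (11) is a continuous function of the Gram matrix of the finitely many vectors $f_{1j}zg_{l1}$ and $f_{1j}z'g_{l1}$. Matrix units lift from $(pMp)^\omega$ and $(qMq)^\omega$. So it is enough to find the matrix units in $M^\omega$.

Apply Lemma 2.2 with $\delta=0.01$. Put
$$n=10^4k,\qquad c=10^{-8},\qquad t=\tau(p)/n,\qquad t'=\tau(q)/n.$$
Let $v\in M^\omega$ be a Haar unitary free from $M$. Then $M$, $vMv^*$ and $v^2Mv^{*2}$ are free. Choose projections $e\in vMv^*$ and $e'\in v^2Mv^{*2}$ of traces $t$ and $t'$. By freeness, $\tau(y^*exe')=tt'\,\tau(y^*x)$ for $x,y\in M$. Thus
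$$Vx=(tt')^{-1/2}\,exe'$$
defines an isometry $V:L^2(M)\to eL^2(M^\omega)e'$.

Let $X$ be the column $(ex_j)_{j\le r}$ and let $Y$ be the row $(y_le')_{l\le s}$. For $z\in Z$, let $\xi(z)$ be the $r\times s$ matrix $XzY$, regarded as a family of vectors. We have $tt'=c\,\tau(p)\tau(q)/k^2$, so Lemma 2.2(iii) says that
$$\Big\|\sum_{j,l}[\xi_{jl}(z)]-c\,V\sigma V^*\Big\|_{\rm Tr}\le0.01\,c.\tag{12}$$
In particular $\|\xi(z)\|^2\le1.01\,c$.

By (i) and (ii) of Lemma 2.2, Lemma 1.3 applies to $X$ and to $Y^*$. We may therefore define a column and a row by
$$(w_j)_{j\le r}=(XX^*)^{-1/2}X,\qquad(w'_l)_{l\le s}=Y(Y^*Y)^{-1/2}.$$
Their entries satisfy
$$w_iw_j^*=\delta_{ij}e,\qquad w_jp=w_j,\qquad w_i'^*w_j'=\delta_{ij}e',\qquad qw_j'=w_j'.\tag{13}$$
The matrix $\zeta(z)=(w_jzw_l')_{j\le r,\,l\le s}$ equals $(XX^*)^{-1/2}\,\xi(z)\,(Y^*Y)^{-1/2}$. Hence
$$\|\zeta(z)-\xi(z)\|\le(0.98^{-2}-1)\|\xi(z)\|\le0.05\,\|\xi(z)\|.$$
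Put $D_0(z)=\sum_{j\le r,\,l\le s}[w_jzw'_l]$. By (1) and (12),
$$\|D_0(z)-c\,V\sigma V^*\|_{\rm Tr}\le(2.05\cdot0.05\cdot1.01+0.01)\,c<c/8.\tag{14}$$

Since $M^\omega$ is a II₁ factor, $\tau(p)=nt$ and $\tau(q)=nt'$, we can extend the two families to $w_1,\dots,w_n$ and $w'_1,\dots,w'_n$ so that (13) still holds. Then $\sum w_j^*w_j=p$ and $\sum w_l'w_l'^*=q$. Put
$$f_{ij}=w_i^*w_j,\qquad g_{ij}=w_i'w_j'^*.$$
The map $\eta\mapsto w_1^*\eta w_1'^*$ is isometric on $eL^2(M^\omega)e'$ and takes $w_jzw'_l$ to $f_{1j}zg_{l1}$. It therefore identifies $D(z)$ with $D_0(z)+D_1(z)$, where $D_1(z)$ is positive and has trace $1-\operatorname{Tr}D_0(z)$. By (14), this trace is at most $1-7c/8$, and
$$\|D(z)-D(z')\|_{\rm Tr}\le\frac c4+2\Big(1-\frac{7c}8\Big)<2-c.\qquad∎$$

**Theorem 2.4.** *If $M$ has small products, then $M$ is tight.*

*Proof.* Let $z_1,z_2,\ldots\in M$ be a dense sequence in the unit sphere of $L^2(M)$. We construct increasing sequences of unital matrix subalgebras $A_N$ and $B_N$ of $M$, starting from $A_0=B_0=\mathbf C1$.

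Suppose $A_{N-1}$ and $B_{N-1}$ have matrix units $(e_{ij})$ and $(e'_{ij})$. Let $p=e_{11}$ and $q=e'_{11}$. Let $Z_N\subset pMq$ consist of the nonzero elements
$$e_{1i}\,z_h\,e'_{j1}\qquad(h\le N),$$
each divided by its $2$-norm. Apply Lemma 2.3 to $Z_N$, obtaining $(f_{ij})$, $(g_{ij})$ and $D$. Let $A_N$ be generated by $A_{N-1}$ and the $f_{ij}$, and let $B_N$ be generated by $B_{N-1}$ and the $g_{ij}$. These are full matrix algebras; for instance, $A_N$ has the matrix units $e_{i1}f_{ab}e_{1j}$. Their sizes tend to infinity, so $R_0=(\bigcup A_N)''$ and $R_1=(\bigcup B_N)''$ are hyperfinite II₁ subfactors of $M$.

Suppose $R_0\vee R_1^{op}\ne B(L^2(M))$. Then its commutant contains a self-adjoint operator $T$ of norm one with both $1$ and $-1$ in its spectrum.

Fix $N$ and use the notation of the $N$-th step. Since $T$ commutes with the left action of the $f_{ij}$ and the right action of the $g_{ij}$, for $y\in Z_N$ we have
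$$\langle Ty,y\rangle=\sum_{j,l}\langle T(f_{1j}yg_{l1}),f_{1j}yg_{l1}\rangle=\operatorname{Tr}(TD(y)).$$
By (11), any two of these numbers differ by less than $2-10^{-8}$. The same computation with $(e_{ij})$ and $(e'_{ij})$ shows that, for $h\le N$, the number $\langle Tz_h,z_h\rangle$ is a convex combination of them. As $N$ is arbitrary,
$$\langle Tz_h,z_h\rangle-\langle Tz_{h'},z_{h'}\rangle\le2-10^{-8}\qquad\text{for all }h,h'.$$
By density, the supremum of the left side is $2$. This is a contradiction. ∎

## §3. Tensor products and small products.

**Lemma 3.1.** *Let $x_1,\dots,x_n\in M$ be orthonormal unitaries and let $v\in M^\omega$ be a Haar unitary free from $M$. Then the unitaries*
$$v\,x_{i_1}\,v\,x_{i_2}\cdots v\,x_{i_\ell}\,v\qquad(\ell\ge0,\ \ 1\le i_1,\dots,i_\ell\le n)\tag{15}$$
*form an orthonormal family.*

*Proof.* Call $\ell$ the length of the word (15). Multiplying $v$ by a scalar of modulus one does not change its joint distribution with $M$. So words of different lengths are orthogonal.

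Let $w$ and $w'$ be distinct words of the same length. Cancelling their common initial part gives $w'^*w=A'^*yA$, where $A$ and $A'$ are words of the form (15) and $y=x_{i'}^*x_i$ with $i\ne i'$. Thus $\tau(y)=0$. Write each letter $x_j$ of $A$ and $A'$ as a scalar plus an element of trace zero. Then $A$ and $A'$ become linear combinations of reduced words that begin and end with positive powers of $v$. Hence $A'^*yA$ is a linear combination of reduced words, and its trace is zero. ∎

**Theorem 3.2.** *If $M_1$ and $M_2$ are II₁ factors with separable preduals, then $M_1\bar\otimes M_2$ is tight. In particular, it is thin.*

*Proof.* We verify Definition 2.1. Let $F\subset M_1\bar\otimes M_2$ be finite and let $\varepsilon>0$. By Lemma 1.2 and the density of the algebraic tensor product, there are orthonormal unitaries $x_1,\dots,x_n\in M_1$ and $y_1,\dots,y_n\in M_2$ such that every element of $F$ is within $\|\cdot\|_2$-distance $\varepsilon$ of
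$$E=\operatorname{span}\{x_i\otimes y_j:1\le i,j\le n\}.$$
Fix an integer $N\ge2n^2/\varepsilon$.

Given unitaries $v_1\in M_1$ and $v_2\in M_2$, let $W_\ell$ be the family of the $n^\ell$ words (15) of length $\ell$ in $v_1$ and the $x_i$. Let $W'_\ell$ be the corresponding family for $v_2$ and the $y_j$. Let $S$ be the disjoint union of the families
$$W_\ell\otimes W'_{N-1-\ell}\qquad(0\le\ell\le N-1).$$
It consists of $m=Nn^{N-1}$ unitaries. By Lemma 3.1, we can choose $v_1$ and $v_2$, from sequences representing free Haar unitaries in $M_1^\omega$ and $M_2^\omega$, so that the Gram matrix of $S$ is as close to the identity as we wish. In particular, $S$ can be made a Bessel family. We use it for both $(a_i)$ and $(b_j)$.

Concatenation gives
$$W_\ell\,x_i\,W_{\ell'}\subset W_{\ell+\ell'+1},\qquad W'_\ell\,y_j\,W'_{\ell'}\subset W'_{\ell+\ell'+1}.$$
Therefore $SES$ is contained in
$$K=\operatorname{span}\bigcup_{\ell=1}^{2N-1}W_\ell\otimes W'_{2N-\ell}.$$
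Multiplication by unitaries preserves the $2$-norm, so condition (a) holds. Finally,
$$\dim K\le(2N-1)\,n^{2N}\le\frac{2n^2}N\,m^2\le\varepsilon m^2,$$
which is condition (b). Now apply Theorem 2.4. ∎

## §4. Lattices and small products.

**Proposition 4.1.** *Let $\Gamma$ be a countably infinite ICC group. Suppose that for every finite $F\subset\Gamma$ and every $\varepsilon>0$ there are nonempty finite sets $S,S'\subset\Gamma$ with $|S|=|S'|$ and $|SFS'|\le\varepsilon|S|^2$. Then $L(\Gamma)$ is tight.*

*Proof.* Any finite subset of $L(\Gamma)$ is within $\|\cdot\|_2$-distance $\varepsilon$ of $\ell^2(F)$, for some finite $F\subset\Gamma$. Definition 2.1 is then satisfied by the orthonormal families $S$ and $S'$ and the subspace $K=\ell^2(SFS')$. Apply Theorem 2.4. ∎

Let $G$ be a connected semisimple real Lie group with trivial centre, no compact factors and real rank $r$. Let $\Gamma$ be a lattice in $G$. By the Borel density theorem, $\Gamma$ is ICC.

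Fix a Cartan decomposition of $G$, with closed positive Weyl chamber $\mathfrak a^+$ and Cartan projection $H:G\to\mathfrak a^+$. Let $m_\alpha$ be the multiplicity of the positive restricted root $\alpha$, and put
$$\ell(g)=\sum_{\alpha>0}m_\alpha\,\alpha(H(g)),\qquad B_R=\{g\in G:\ell(g)\le R\}.$$
Let $d=\sum m_\alpha$. In the inner product given by the Cartan involution, $e^{\ell(g)}$ is the product of the $d$ largest singular values of $\operatorname{Ad}(g)$, which is the norm of $\bigwedge^d\operatorname{Ad}(g)$. Hence $\ell$ is continuous and $\ell(gh)\le\ell(g)+\ell(h)$.

The following estimate is proved by the standard method of counting lattice points through mixing.

**Lemma 4.2.** *There is $C\ge1$ such that, for all large $R$,*
$$C^{-1}R^{r-1}e^R\le|\Gamma\cap B_R|\le C\,R^{r-1}e^R.$$

*Proof.* Let $t_1,\dots,t_r\ge0$ be the values of the simple roots at $H=H(g)$. Then $\ell=\sum n_it_i$ with all $n_i>0$. Up to a constant, the image of Haar measure under the Cartan projection is
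$$\prod_{\alpha>0}(\sinh\alpha(H))^{m_\alpha}\,dt_1\cdots dt_r;$$
see [6, Ch. I, §5]. This density is at most $e^\ell$, and it is at least $4^{-d}e^\ell$ when all $t_i\ge1$. For fixed $t_0\ge1$, let $B_R'$ be the part of $B_R$ on which all $t_i\ge t_0$. Integrating over the level sets of $\ell$, we see that $\operatorname{vol}(B_R)$ and $\operatorname{vol}(B_R')$ are both comparable to $R^{r-1}e^R$ as $R\to\infty$.

Let $O$ be a relatively compact symmetric open neighbourhood of the identity with $O^2\cap\Gamma=\{1\}$, and let $b=\sup_O\ell$. The sets $O\gamma$, for $\gamma\in\Gamma\cap B_R$, are disjoint and lie in $B_{R+b}$. This gives the upper bound.

Let $\varphi\in L^2(G/\Gamma)$ be the indicator function of the image of $O$. Then
$$\langle g\varphi,\varphi\rangle=\sum_{\gamma\in\Gamma}\operatorname{vol}(gO\cap O\gamma).$$
Each summand has integral $\operatorname{vol}(O)^2$ over $G$, and vanishes on $B_R$ unless $\gamma\in B_{R+2b}$. Therefore
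$$\operatorname{vol}(O)^2\,|\Gamma\cap B_{R+2b}|\ge\int_{B'_R}\langle g\varphi,\varphi\rangle\,dg.\tag{16}$$

The Howe–Moore theorem [7] says that the matrix coefficients of a unitary representation of $G$ vanish at infinity if no simple factor of $G$ has a nonzero invariant vector. Decompose $L^2(G/\Gamma)$ into invariant subspaces on each of which every simple factor either acts trivially or has no nonzero invariant vector. On each subspace other than the constants, apply the theorem to the product of the factors that act nontrivially. When $\min_it_i\to\infty$, every simple component of $g$ tends to infinity, and so
$$\langle g\varphi,\varphi\rangle\to\operatorname{vol}(O)^2/\operatorname{vol}(G/\Gamma).$$
Thus, if $t_0$ is large enough, the integrand in (16) is bounded below by a positive constant. This gives the lower bound. ∎

**Theorem 4.3.** *Let $\Gamma$ be a lattice in a connected semisimple real Lie group with trivial centre, no compact factors and real rank at least two. Then $L(\Gamma)$ is tight. In particular, it is thin.*

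*Proof.* Let $F\subset\Gamma$ be finite and nonempty, let $b=\max_F\ell$, and let $S=\Gamma\cap B_R$. Then $SFS\subset\Gamma\cap B_{2R+b}$. By Lemma 4.2,
$$\frac{|SFS|}{|S|^2}\le C^3e^b\,\frac{(2R+b)^{r-1}}{R^{2(r-1)}}$$
for large $R$. Since $r\ge2$, this tends to $0$. Apply Proposition 4.1 with $S'=S$. ∎

The theorem covers the property (T) factors $L(PSL_n(\mathbf Z))$ for $n\ge3$. It also covers the factors of irreducible lattices in $PSL_2(\mathbf R)\times PSL_2(\mathbf R)$, which are prime by [2].

The same argument applies to word metrics.

**Corollary 4.4.** *Let $\Gamma$ be an infinite ICC group with a finite generating set. Let $\beta(R)$ be the cardinality of the ball of radius $R$ in the word metric, and let $h=\lim R^{-1}\log\beta(R)$. If $\beta(R)e^{-hR}$ is unbounded, then $L(\Gamma)$ is tight.*

*Proof.* Suppose there is $c>0$ with $\beta(2R)\ge c\,\beta(R)^2$ for all $R$. Then $c\,\beta(2^jR)\ge(c\,\beta(R))^{2^j}$ for all $j$. Letting $j\to\infty$ gives $c\,\beta(R)\le e^{hR}$, contrary to the hypothesis. Hence $\inf_R\beta(2R)/\beta(R)^2=0$.

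If $S$ is the ball of radius $R$ and $F$ lies in the ball of radius $b$, then $|SFS|\le\beta(2R+b)\le\beta(b)\beta(2R)$. So Proposition 4.1 applies. ∎

**Remark 4.5.** By Theorem 2.4 and the free entropy estimate of Ge and Popa [3], the free group factors do not have small products. Thus, by Theorem 3.2, a tensor product can be tight although neither of its factors is weakly thin.
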